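\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theos}{Theorem}[section]
\newtheorem{coros}{Corollary}[section]
\newtheorem{lemms}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defis}{Definition}[section]
\newtheorem{rems}{Remark}[section]
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title{Linearization of non-abelian groups of germs of $(\C^n,0)$, totally real manifolds and CR singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a formally linearizable group of germs of holomorphic diffeomorphisms of $(\C^n,0)$ is holomorphically linearizable whenever the Zariski closure of its linear part is semisimple. No arithmetical condition is imposed. For any completely reducible linear part, the same conclusion holds under a Brjuno condition which involves only the characters of the Zariski closure. As a consequence, the finitely generated groups all of whose holomorphic actions are linearizable at a fixed point are exactly those whose finite dimensional representations are completely reducible. We apply this to the straightening of families of totally real submanifolds and to the equivalence of CR singularities with quadrics.

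The main tool is an expansion property of unbounded Zariski dense subgroups, which is uniform over all irreducible representations.
\end{abstract}

\tableofcontents

\section{Introduction}

This article is concerned with the convergence of formal linearizations for non-abelian groups of germs, and with two questions of local complex geometry in which such groups occur. In both questions a formal change of coordinates brings a real analytic object to its model, and we ask for a holomorphic one. The classical answers assume that an associated group is abelian and that its eigenvalues satisfy a small divisors condition. We shall show that the small divisors come only from the abelian part of the group.

The first question is whether a family of totally real $n$-submanifolds of $(\C^n,0)$ can be mapped onto a family of planes. Pairs were studied by S. Webster \cite{Web}. L. Stolovitch \cite{Sto} considered any number of submanifolds and the group generated by the products of two of their reflections. He straightened the family when this group is abelian, formally linearizable, non-resonant and of Brjuno type. For $n\geq 2$, three planes in general position give a group which is far from abelian. We shall see that formal straightening then implies holomorphic straightening, with no arithmetical condition.

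The second question goes back to J. Moser and S. Webster \cite{MW}. A real analytic surface of $\C^2$ which is formally equivalent to a hyperbolic Bishop quadric is holomorphically equivalent to it under a diophantine condition, and may fail to be so otherwise. Both facts are due to X. Gong \cite{Go1,Go2}; see \cite{Chen} on the sharpness of the Brjuno condition in this problem. Gong and Stolovitch \cite{GS} extended the positive result to products of quadrics, again under a small divisors condition. We shall consider the quadrics of $\C^{2p}$, $p\geq2$, which have $2^p$ deck transformations. For the general one, no such condition is needed.

Both results come from the following statement, which is contained in our main result, Theorem \ref{main}.

\begin{quote}
\emph{Let $G$ be a formally linearizable group of germs of holomorphic diffeomorphisms of $(\C^n,0)$. If the Zariski closure of its linear part is semisimple, then $G$ is holomorphically linearizable. If the closure is reductive, the same holds under a Brjuno condition on its characters.}
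\end{quote}

For one germ with diagonal linear part, this is the theorem of A. Brjuno and H. R\"ussmann \cite{Br,Ru}. Commuting germs were treated by T. Gramchev and M. Yoshino \cite{GY}, Stolovitch \cite{Sto} and J. Raissy \cite{Ra}. Among non-abelian groups, compact groups are linearized by averaging. Analytic actions of connected semisimple Lie groups were linearized by A. Kushnirenko \cite{Ku} and by V. Guillemin and S. Sternberg \cite{GuS}, and those of higher rank lattices by G. Cairns and \'E. Ghys \cite{CG}. We know of no earlier result for arbitrary Zariski dense subgroups. Such a subgroup may be free, it may have transcendental entries, and it need not contain any element to which the Brjuno--R\"ussmann theorem applies. For instance, for a residual set of pairs in $SU(2)$, every non-trivial word violates the Brjuno condition.

The proof requires a lower bound for the cohomological equation in all irreducible representations at once. For the simple factors in which the linear part is bounded, a polynomial bound is due to D. Dolgopyat \cite{Do} (see \cite{Va} for a sharper one). It was used by Dolgopyat and R. Krikorian \cite{DK} to linearize diffeomorphisms of spheres. The unbounded factors call for a different argument. We show that one finite subset of the group expands every vector of every non-trivial irreducible representation (Theorem \ref{expansion}). This may be seen as a quantitative form of the theorem of W. Barth and M. Otte \cite{BO} on invariant holomorphic functions. Its proof uses Lelong numbers on the flag variety, in the spirit of the Schwarz lemma of E. Bombieri \cite{Bo}.

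A second difficulty is that an unbounded linear group preserves no ball. We use the classical Newton step of the Siegel problem (see \cite{Ze}), arranged so that the unknown is never estimated after composition with a linear part.

\section{Groups of diffeomorphisms of $(\C^n,0)$ with completely reducible linear part}

Let $G$ be a group of germs of holomorphic diffeomorphisms of $(\C^n,0)$, not necessarily finitely generated. Its {\bf linear part} is $\Gamma=\{Df(0): f\in G\}$. We say that $G$ is {\bf formally} (resp. {\bf holomorphically}) {\bf linearizable} if there is a formal (resp. convergent) map $\Phi=\Id+O(2)$ such that
$$
f\circ\Phi=\Phi\circ Df(0)\quad\text{for all } f\in G .
$$
Here $O(m)$ stands for terms of degree at least $m$.

Let $H$ be the Zariski closure of $\Gamma$ in $GL_n(\C)$, let $H^0$ be its identity component and let $H'=[H^0,H^0]$. The action of $\Gamma$ on $\C^n$ is completely reducible if and only if $H$ is reductive. In that case $H'$ is a connected semisimple normal subgroup of $H$, and $H^0/H'$ is a torus. The group $H$ acts on the space $V_m$ of homogeneous polynomial maps $\C^n\to\C^n$ of degree $m$ by
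$$
\gamma\cdot u=\gamma\circ u\circ\gamma^{-1}.
$$

Let $H_*$ be a subgroup of $H$ containing $H^0$ and such that $H_*/H'$ is abelian, for instance $H_*=H^0$. Let ${\cal X}_k$ be the set of non-trivial characters of $H_*$ by which $H_*$ acts on some line of some $V_m$, $2\leq m\leq 2^k$. For a finite set $S_0\subset\Gamma\cap H_*$, we put
$$
\omega_k=\min\Big(\{1\}\cup\big\{\max_{\gamma\in S_0}|\chi(\gamma)-1| \;:\; \chi\in{\cal X}_k\big\}\Big).
$$

\begin{defis}
We say that $\Gamma$ is {\bf centrally Brjuno} if it is completely reducible and if $H_*$ and $S_0$ can be chosen so that all the $\omega_k$ are positive and
$$
\sum_{k\geq1}2^{-k}\ln\frac1{\omega_k}<+\infty .
$$
\end{defis}

\begin{theos}\label{main}
Assume that the linear part $\Gamma$ of $G$ is centrally Brjuno. If $G$ is formally linearizable, then it is holomorphically linearizable.

The assumption on $\Gamma$ is automatically satisfied in each of the following cases:
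\begin{enumerate}
\item $H^0$ is semisimple;
\item $H$ is reductive and $H'$ has no non-constant invariant polynomial.
\end{enumerate}
\end{theos}

\begin{rems}
When $\Gamma$ is generated by diagonal matrices, we may take $H_*=H$. We then recover the linearization theorem of \cite{Sto} for the zero ideal. In the other direction, complete reducibility cannot be dropped. A Jordan block whose eigenvalue has modulus one and is not a root of unity has formally linearizable perturbations which are not holomorphically linearizable \cite{Yo}.
\end{rems}

Without any arithmetical condition, we still obtain an invariant analytic set on which the group is linear. Let ${\cal I}$ be the ideal of ${\cal O}_n$ generated by the $H'$-invariant polynomials which vanish at the origin.

\begin{coros}\label{ideal}
Let $G$ be formally linearizable, with completely reducible linear part. There are holomorphic coordinates in which, for every $f\in G$, the germ $Df(0)^{-1}\circ f$ commutes with $H'$ and the components of $f-Df(0)$ belong to ${\cal I}$.
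\end{coros}

The next statement describes all the finitely generated groups for which the linearization theorem of finite groups remains true.

\begin{coros}\label{abstract}
For a finitely generated group $\Lambda$, the following are equivalent:
\begin{enumerate}
\item for every $n$, every action of $\Lambda$ by germs of holomorphic diffeomorphisms of $(\C^n,0)$ is holomorphically linearizable;
\item every finite dimensional complex representation of $\Lambda$ is completely reducible.
\end{enumerate}
\end{coros}

Finally, the remaining arithmetical condition is optimal in the following situation.

\begin{coros}\label{sharp}
Let $\Gamma\subset GL_n(\C)$ be a group such that $H^0$ acts irreducibly and $\det\Gamma$ is generated by one number $\mu$. There is a group with linear part $\Gamma$ which is formally but not holomorphically linearizable if and only if both of the following conditions hold:
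\begin{enumerate}
\item $H'$ has a non-constant invariant polynomial;
\item $\mu=e^{2i\pi\alpha}$, where $\alpha$ is real, irrational and not a Brjuno number.
\end{enumerate}
\end{coros}

\subsection{Uniform expansion}

Let $L$ be a connected and simply connected complex semisimple group, with fundamental weights $\varpi_1,\ldots,\varpi_r$. For a dominant weight $\lambda=\sum n_l\varpi_l$, we put $|\lambda|=\sum n_l$ and we denote by $W_\lambda$ the irreducible representation of highest weight $\lambda$. We fix a maximal compact subgroup $K$ of $L$. Each $W_\lambda$ has a $K$-invariant hermitian norm, which is unique up to a factor.

\begin{theos}\label{expansion}
Let $\Gamma$ be a Zariski dense subgroup of $L$ whose projection on each simple factor is unbounded. There is a finite set $S\subset\Gamma$ such that, for all $\lambda$ and all $v\in W_\lambda$,
$$
\frac1{\# S}\sum_{\gamma\in S}\|\gamma v\|^2\geq 4^{|\lambda|}\|v\|^2 .
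$$
\end{theos}

We shall use two facts about a compact connected K\"ahler manifold $(X,\omega)$. Recall that an upper semicontinuous integrable function $\psi$ is $\omega$-plurisubharmonic ($\omega$-psh) if it is locally the sum of a smooth function and a plurisubharmonic one, and if $\omega+dd^c\psi\geq0$.
\begin{itemize}
\item The $\omega$-psh functions with $\sup\psi=0$ form a compact subset of $L^1(X)$ \cite{GZ}.
\item For such a function and for $c>0$, the points where its Lelong number is at least $c$ form a proper closed analytic subset of $X$ \cite{Siu}.
\end{itemize}

\begin{lemms}\label{lelong}
Assume that $X$ is projective. Let $\Omega\subset X$ be Zariski dense and let $a,b>0$. There are a finite set $\Sigma\subset\Omega$ and an integer $k_0$ such that, for every $k\geq k_0$ and every $\omega$-psh function $\psi$,
$$
\max_{y\in\Sigma}\ \sup_{B(y,e^{-bk})}\psi\ \geq\ \sup_X\psi-ak .
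$$
\end{lemms}

\begin{proof}
Choose a Zariski dense sequence $y_1,y_2,\ldots$ in $\Omega$. If the lemma is false, then for each $j$ there are $k_j\geq j$ and an $\omega$-psh function $\psi_j$ such that
$$
\sup_X\psi_j=0,\qquad \psi_j\leq-ak_j\ \text{ on } B(y_l,e^{-bk_j})\ \text{ for all } l\leq j .
$$
We may assume that $\psi_j$ converges in $L^1$ to an $\omega$-psh function $\psi$.

Fix $l$, and take coordinates $z$ centered at $y_l$ and defined near the closed unit ball. There are constants $C,c>0$ such that, for $j\geq l$, the function $\psi_j+C(|z|^2-1)$ is plurisubharmonic, non-positive on the unit ball, and at most $-ak_j$ for $|z|\leq ce^{-bk_j}$. Its maximum on the sphere $|z|=s$ is a convex function of $\ln s$. Hence
$$
\psi_j(z)\leq \frac{ak_j}{bk_j-\ln c}\,\ln|z|+C\qquad\text{for } ce^{-bk_j}\leq|z|\leq1 .
$$
In the limit, $\psi\leq (a/b)\ln|z|+C$. Thus $\psi$ has Lelong number at least $a/b$ at every $y_l$. By the theorems of Siu and Chow, all the $y_l$ lie in a proper algebraic subset, which is a contradiction.
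\end{proof}

\begin{proof}[Proof of Theorem \ref{expansion}]
We may assume that $\lambda\neq0$. Since the dual of $W_\lambda$ has a highest weight of the same length, it is enough to treat $v\in W_\lambda^*$.

\medskip
\emph{Functions on the flag variety.} Let $X$ be the variety of Borel subgroups of $L$. For $\xi\in X$, let $e_l(\xi)$ be a unit vector of the line of $W_{\varpi_l}$ fixed by $\xi$. Let $\omega$ be the sum of the pull-backs of the Fubini--Study forms by the maps $\xi\mapsto[e_l(\xi)]$. We realize $W_\lambda$ inside $\bigotimes_l W_{\varpi_l}^{\otimes n_l}$. It is spanned by the unit vectors $e_\lambda(\xi)=\bigotimes_l e_l(\xi)^{\otimes n_l}$, each of which is defined up to a phase.

For $v\in W_\lambda^*$ of norm one and $\gamma\in L$, we set
$$
\psi_v(\xi)=\frac{\ln|v(e_\lambda(\xi))|}{|\lambda|},\qquad
\sigma_\lambda(\gamma,\xi)=\frac{\ln\|\gamma e_\lambda(\xi)\|}{|\lambda|}=\sum_l\frac{n_l}{|\lambda|}\ln\|\gamma e_l(\xi)\| .
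$$
The function $\psi_v$ is $\omega$-psh. By Schur's orthogonality relations, the mean of $|v(e_\lambda(\xi))|^2$ over $X$ is $1/\dim W_\lambda$. Since $\dim W_\lambda\leq(\max_l\dim W_{\varpi_l})^{|\lambda|}$, we get
\begin{equation}\label{sup}
\sup_X\psi_v\geq-C_0,
\end{equation}
where $C_0$ does not depend on $\lambda$ or $v$.

The functions $\sigma_\lambda(\gamma,\cdot)$ are convex combinations of $r$ continuous functions, and
$$
\sigma_\lambda(\gamma\gamma',\xi)=\sigma_\lambda(\gamma,\gamma'\xi)+\sigma_\lambda(\gamma',\xi).
$$
Evaluating $\gamma^{-1}v$ at $e_\lambda(\xi)$, we obtain
\begin{equation}\label{eval}
\frac{\ln\|\gamma^{-1}v\|}{|\lambda|}\geq\psi_v(\gamma\xi)+\sigma_\lambda(\gamma,\xi)\qquad\text{for all }\xi\in X .
\end{equation}

\emph{Expanding elements.} For each $i$, the image of $\Gamma$ in $GL(W_{\varpi_i})$ is irreducible and unbounded. By Burnside's theorem it spans the whole matrix algebra, so its traces are unbounded. Hence some $g_i\in\Gamma$ has spectral radius $\varrho_i>1$ on $W_{\varpi_i}$.

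Write the semisimple part of $g_i$ as the product of an elliptic element and of $\exp Y$, where $Y$ has real weights. The element $g_i$ lies in the centralizer of $Y$, which is a Levi subgroup. Choose a Borel subgroup of this centralizer containing $g_i$, and add to it the root spaces on which $\mathrm{ad}\,Y$ is positive. We get a point $\xi_i\in X$, fixed by $g_i$, for which $Y$ is dominant. Therefore, for each $l$, the number $\|g_ie_l(\xi_i)\|$ is the spectral radius of $g_i$ on $W_{\varpi_l}$. It is at least $1$, and it is equal to $\varrho_i$ for $l=i$.

Put $4a=r^{-1}\min_i\ln\varrho_i$. For each $\lambda$ there is an index $i$ with $n_i\geq|\lambda|/r$, and then $\sigma_\lambda(g_i,\xi_i)\geq4a$. By equicontinuity,
\begin{equation}\label{near}
\sigma_\lambda(g_i,\cdot)\geq3a\quad\text{on a neighbourhood of $\xi_i$ which does not depend on $\lambda$.}
\end{equation}
Let $b>0$ be such that all the maps $g_i^{-1}:X\to X$ are $e^b$-Lipschitz.

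\medskip
\emph{Conclusion.} The orbit $\Gamma\xi_i$ is Zariski dense in $X$. We apply Lemma \ref{lelong} to it, with the constants $a$ and $3b$, and we write the resulting finite set as $D_i\xi_i$ with $D_i\subset\Gamma$ finite. Let $k$ be a large integer, and let
$$
S=\{(\delta g_i^k)^{-1}\;:\;1\leq i\leq r,\ \delta\in D_i\}.
$$
The cardinality of $S$ is bounded independently of $k$.

Given $\lambda$ and $v$, choose $i$ as above. By Lemma \ref{lelong} and (\ref{sup}), there are $\delta\in D_i$ and $\eta\in B(\delta\xi_i,e^{-3bk})$ such that $\psi_v(\eta)\geq-ak-C_0-1$. For $k$ large, $\delta^{-1}\eta$ lies in $B(\xi_i,e^{-2bk})$. So the points $g_i^{-j}\delta^{-1}\eta$, $0\leq j\leq k$, lie in $B(\xi_i,e^{-bk})$, where (\ref{near}) holds. With $\gamma=\delta g_i^k$ and $\xi=\gamma^{-1}\eta$, the cocycle relation gives $\sigma_\lambda(\gamma,\xi)\geq3ak-C_1$, where $C_1$ depends only on the sets $D_i$. By (\ref{eval}),
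$$
\|\gamma^{-1}v\|\geq\exp\big((2ak-C_0-C_1-1)|\lambda|\big).
$$
None of the requirements on $k$ depends on $\lambda$ or $v$. It remains to take $k$ so large that $\exp(2(2ak-C_0-C_1-1))\geq4\,\#S$.
\end{proof}

\subsection{Bounded factors}

The next lemma is due to Dolgopyat \cite{Do}. For completeness, we recall its proof, which is the commutator argument of Solovay and Kitaev \cite{Ki}. We keep the notation $L$, $K$, $W_\lambda$.

\begin{lemms}\label{compact}
Let $\Gamma$ be a dense subgroup of $K$. There are a finite set $S\subset\Gamma$ and constants $c,A>0$ such that, for all $\lambda\neq0$ and $v\in W_\lambda$,
$$
\max_{\gamma\in S}\|\gamma v-v\|\geq c|\lambda|^{-A}\|v\| .
$$
\end{lemms}

\begin{proof}
We use a bi-invariant distance on $K$. The Lie algebra of $K$ has a basis of the form $[X_1,Y_1],\ldots,[X_s,Y_s]$. Let $S\subset\Gamma$ be a finite symmetric $\varepsilon_0$-dense subset of $K$, where $\varepsilon_0$ is small.

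Assume that the words of length at most $\ell$ in $S$ are $\varepsilon$-dense, with $\varepsilon\leq\varepsilon_0$. Any $g\in K$ can be written $g=w\exp\sum t_i[X_i,Y_i]$, where $w$ is such a word and $t_i=O(\varepsilon)$. Choose words $a_i$, $b_i$ of length at most $\ell$ which are $\varepsilon$-close to $\exp(t_i\varepsilon^{-1/2}X_i)$ and $\exp(\varepsilon^{1/2}Y_i)$. By the Campbell--Hausdorff formula, the distance from $g$ to $w\prod_i a_ib_ia_i^{-1}b_i^{-1}$ is $O(\varepsilon^{3/2})$. It is less than $\varepsilon/2$ if $\varepsilon_0$ is small enough. So the words of length at most $(4s+1)\ell$ are $\varepsilon/2$-dense. By induction, the words of length at most $C\varepsilon^{-A}$ are $\varepsilon$-dense, where $A=\log_2(4s+1)$.

Let $\|v\|=1$. Since $\int_K gv\,dg=0$, some $g\in K$ satisfies $\|gv-v\|\geq1$. The map $g\mapsto gv$ is $C|\lambda|$-Lipschitz. Hence some word $w$ of length $O(|\lambda|^A)$ satisfies $\|wv-v\|\geq1/2$. Its letters are isometries, so one of them moves $v$ by at least $c|\lambda|^{-A}$.
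\end{proof}

\subsection{The cohomological equation}

We return to $\Gamma\subset GL_n(\C)$. Given a hermitian product on $\C^n$ and orthonormal coordinates, we define the norm of a homogeneous polynomial $P=\sum p_Qz^Q$ of degree $m$ by
$$
\|P\|^2=\sum_{|Q|=m}\frac{Q!}{m!}|p_Q|^2 .
$$
This is the Hilbert norm of $P$ as a symmetric tensor. It is invariant under the unitary group, and
\begin{equation}\label{norms}
\|P_1P_2\|\leq\|P_1\|\,\|P_2\|,\qquad \sum_i\|\partial_iP\|^2=m^2\|P\|^2,\qquad |P(z)|\leq\|P\|\,|z|^m .
\end{equation}
For a vector or a matrix of homogeneous polynomials, we add the squares of the norms of the entries. The first inequality then holds for matrix products too.

\begin{prop}\label{gap}
Assume that $H$ is reductive and that $H/H'$ is abelian. Let $\omega_k$ be defined by $H_*=H$ and by a finite set $S_0$. There are a hermitian product on $\C^n$, a finite symmetric set $S\subset\Gamma$ and constants $c,A>0$ with the following property. If $2\leq m\leq2^k$ and if $u\in V_m$ is orthogonal to the space $V_m^H$ of $H$-invariant elements, then
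$$
\Big(\sum_{\gamma\in S}\|\gamma\cdot u-u\|^2\Big)^{1/2}\geq c\,m^{-A}\omega_k\|u\| .
$$
\end{prop}

\begin{proof}
We have $[H,H]=H'$, so $[\Gamma,\Gamma]$ is a Zariski dense subgroup of $H'$. Let $\tilde\Gamma$ be its preimage in the universal cover of $H'$. We write this cover as $L_1\times L_2$, where $L_2$ is the product of the simple factors in which $\tilde\Gamma$ is bounded. The closure $K_2$ of the projection of $\tilde\Gamma$ on $L_2$ is compact and Zariski dense, so it is a maximal compact subgroup of $L_2$. Let $K_1$ be any maximal compact subgroup of $L_1$.

We choose a hermitian product on $\C^n$ which is invariant under a maximal compact subgroup of $H$ containing the image of $K_1\times K_2$. Then the orthogonal complement of an $H$-submodule of $V_m$ is an $H$-submodule, and similarly for $H'$.

We apply Theorem \ref{expansion} and Lemma \ref{compact} to the two projections of $\tilde\Gamma$, and we lift the resulting sets to finite subsets $S_1$, $S_2$ of $\tilde\Gamma$. Let $S$ consist of $S_0$, of the images of $S_1$ and $S_2$, and of their inverses.

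Let $W\subset V_m$ be a non-trivial irreducible $H'$-submodule. As a hermitian module, $W=W_{\lambda_1}\otimes W_{\lambda_2}$, where $|\lambda_2|=O(m)$. There are two cases.
\begin{itemize}
\item If $\lambda_1\neq0$, we use that the second component of $\gamma=(\gamma_1,\gamma_2)\in S_1$ acts isometrically, so that $\|\gamma\cdot u\|=\|(\gamma_1\otimes1)u\|$. Expanding $u\in W$ along an orthonormal basis of $W_{\lambda_2}$, we see that the mean of $\|\gamma\cdot u\|^2$ over $S_1$ is at least $4\|u\|^2$. Hence $\|\gamma\cdot u-u\|\geq\|u\|$ for some $\gamma\in S_1$.
\item If $\lambda_1=0$, Lemma \ref{compact} gives $\|\gamma\cdot u-u\|\geq cm^{-A}\|u\|$ for some $\gamma\in S_2$.
\end{itemize}
The space $(V_m^{H'})^\perp$ is an orthogonal sum of such modules $W$, each of which is stable under $S_1\cup S_2$. Adding the squares, we obtain the required inequality on this space.

The group $H$ acts on $V_m^{H'}$ through its abelian quotient $H/H'$. So $V_m^{H'}$ is the orthogonal sum of $V_m^H$ and of lines on which $H$ acts by characters of ${\cal X}_k$. On these lines, the inequality follows from the definition of $\omega_k$. Finally, these lines and $(V_m^{H'})^\perp$ are mutually orthogonal and stable under $S$, so the inequality holds on their sum.
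\end{proof}

\subsection{Convergence}

\begin{lemms}\label{average}
Let ${\cal G}$ be a group of germs of holomorphic or anti-holomorphic diffeomorphisms of $(\C^n,0)$. Assume that it has a holomorphically linearizable subgroup $G_*$ of finite index. Then a holomorphic germ tangent to the identity conjugates every element of ${\cal G}$ to its linear part.
\end{lemms}

\begin{proof}
We may assume that $G_*$ is linear. The holomorphic germ $Dg(0)^{-1}\circ g$ then depends only on the coset $G_*g$. Let $h$ be its mean over the cosets. It is tangent to the identity. Since right multiplication by $g\in{\cal G}$ permutes the cosets, we have $h\circ g=Dg(0)\circ h$.
\end{proof}

\begin{rems}
Applied to the group generated by $G$ and by complex conjugation, this lemma shows that Theorem \ref{main} also holds for real analytic germs of $(\R^n,0)$.
\end{rems}

\begin{proof}[Proof of Theorem \ref{main}]
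We begin with the last assertion, taking $H_*=H^0$. In the first case, $H^0$ has no non-trivial character. In the second case, we use Hilbert's theorem: the $H'$-equivariant polynomial maps form a finitely generated module over the ring of $H'$-invariants. This module is therefore finite dimensional, and $\bigcup_k{\cal X}_k$ is finite. As $\Gamma\cap H^0$ is Zariski dense in $H^0$, a suitable $S_0$ gives $\inf_k\omega_k>0$.

We now prove the first assertion. By Lemma \ref{average}, we may replace $G$ by $\{f\in G:Df(0)\in H_*\}$, and so assume that $H=H_*$. We take the hermitian product and the set $S$ of Proposition \ref{gap}. For $\gamma\in S$, let $f_\gamma\in G$ have linear part $\gamma$.

If $u=\sum u_m$ is a formal series with vector or matrix values, we put $\|u\|_r=\sum r^m\|u_m\|$, and we denote by $J^Nu$ its Taylor polynomial of degree $N$. By (\ref{norms}), $\|\cdot\|_r$ is submultiplicative. If $P(0)=0$ and $\|DP-I\|_r\leq1/2$, then $\|P\|_r\leq(\sqrt n+1)r$ and $\|(DP)^{-1}\|_r\leq\sqrt n+1$. Substitute $P$ in the convergent series $f_\gamma$ and $(Df_\gamma)^{-1}$. We find $r_0>0$ and $C$ such that, for $r\leq r_0$ and for all such $P$,
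\begin{equation}\label{apriori}
\|f_\gamma\circ P\|_r\leq Cr,\qquad\big\|\big(D(f_\gamma\circ P)\big)^{-1}\big\|_r\leq C\qquad(\gamma\in S).
\end{equation}

We shall construct polynomial maps $P_j$ and decreasing radii $r_j$, starting from $P_0=\Id$ and $r_0$, such that:
\begin{itemize}
\item $P_j$ is the Taylor polynomial of degree $2^j$ of a formal linearization of $G$, and $J^{2^j}P_{j+1}=P_j$;
\item $\|DP_j-I\|_{r_j}\leq\frac12-2^{-j-1}$.
\end{itemize}
Assume that $P=P_j$ and $r=r_j$ have been constructed, and put $N=2^j$. Let $\Phi$ be a formal linearization with $J^N\Phi=P$. We write
$$
\Phi=P+DP\,v,\qquad v=O(N+1).
$$
Let $v^0$ be the sum of the orthogonal projections of the $v_m$ on the spaces $V_m^H$. Since $\Id-v^0$ commutes with $\Gamma$, the map
$$
\Phi\circ(\Id-v^0)=P+DP\,(v-v^0)+O(2N+1)
$$
is another formal linearization. So we may assume that $v_m$ is orthogonal to $V_m^H$ for $m\leq2N$. We then set
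$$
P_{j+1}=J^{2N}\Phi=P+J^{2N}(DP\,v).
$$

Modulo $O(2N+1)$, the equation $f_\gamma\circ\Phi=\Phi\circ\gamma$ reads
$$
f_\gamma\circ P+D(f_\gamma\circ P)\,v=P\circ\gamma+D(P\circ\gamma)\,(\gamma^{-1}\cdot v).
$$
In particular $P\circ\gamma=J^N(f_\gamma\circ P)$, so that $D(P\circ\gamma)=D(f_\gamma\circ P)+O(N)$. This allows us to eliminate $P\circ\gamma$:
$$
\gamma^{-1}\cdot v-v=\big(D(f_\gamma\circ P)\big)^{-1}\big(f_\gamma\circ P-J^N(f_\gamma\circ P)\big)+O(2N+1).
$$
By (\ref{apriori}), we get $\|J^{2N}(\gamma^{-1}\cdot v-v)\|_r\leq C^2r$ for all $\gamma\in S$. Applying Proposition \ref{gap} in each degree and multiplying by $DP$, we obtain
$$
\|P_{j+1}-P_j\|_r\leq C'r\,N^A/\omega_{j+1},
$$
where $C'\geq1$ does not depend on $j$. The terms of $P_{j+1}-P_j$ have degrees between $N+1$ and $2N$. Hence, for $r_{j+1}=e^{-\delta_j}r_j$ with $\delta_j>0$,
$$
\|DP_{j+1}-DP_j\|_{r_{j+1}}\leq2C'N^{A+1}e^{-N\delta_j}/\omega_{j+1}.
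$$
The right hand side is equal to $2^{-j-2}$ for
$$
\delta_j=2^{-j}\ln\big(8C'\,2^{(A+2)j}/\omega_{j+1}\big).
$$
This completes the induction.

Since $\Gamma$ is centrally Brjuno, $\sum\delta_j$ is finite, and $r_\infty=\lim r_j$ is positive. The $P_j$ are the Taylor polynomials of a formal map $\Phi_\infty$. It linearizes every element of $G$, because it does so to every order. It satisfies $\|D\Phi_\infty-I\|_{r_\infty}\leq1/2$, so it converges on the ball of radius $r_\infty$.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{ideal}]
Let $G'$ be the commutator subgroup of $\{f\in G: Df(0)\in H^0\}$. Its linear part is Zariski dense in $H'$. By Theorem \ref{main}, we may assume that $G'$ is linear. A formal linearization $\Phi$ of $G$ then commutes with $G'$, hence with $H'$. So do its Taylor polynomials.

Let $d\geq1$ bound the degrees of a set of homogeneous generators of the module of $H'$-equivariant polynomial maps. Every equivariant homogeneous map of degree greater than $d$ has its components in ${\cal I}$. After conjugation by $J^d\Phi$, the element $f\in G$ with linear part $\gamma$ becomes $\Theta\circ\gamma\circ\Theta^{-1}$, where $\Theta=\Id+O(d+1)$ commutes with $H'$. Since $\gamma$ normalizes $H'$, the germ $\gamma^{-1}\circ f=\Id+O(d+1)$ commutes with $H'$. The conclusion follows, because ideals of ${\cal O}_n$ are closed in the Krull topology.
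\end{proof}

\begin{proof}[Proof of Corollary \ref{abstract}]
The second property is equivalent to the vanishing of $H^1(\Lambda,W)$ for every finite dimensional module $W$.

Assume that it holds, and consider an action of $\Lambda$ on $(\C^n,0)$. If the action is linear up to degree $m-1$, its terms of degree $m$ define a cocycle with values in $V_m$. This cocycle is a coboundary, so these terms can be removed. Thus the action is formally linearizable.

Its linear part is completely reducible. If $H^0$ were not semisimple, it would have a non-trivial character. A subgroup $\Lambda_0$ of finite index would then have an infinite, finitely generated abelian quotient, whence $H^1(\Lambda_0,\C)\neq0$. By Shapiro's lemma, this contradicts the assumption. So Theorem \ref{main} applies.

Conversely, let $c:\Lambda\to W$ be a cocycle. Then $\Lambda$ acts on $W\times\C$ by $(x,t)\mapsto(\gamma x+t^2c(\gamma),t)$. Suppose that $\Phi$ linearizes this action, and let $w$ be the coefficient of $t^2$ in the $W$-component of $\Phi(0,t)$. Then $\gamma w+c(\gamma)=w$, so $c$ is a coboundary.
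\end{proof}

\begin{proof}[Proof of Corollary \ref{sharp}]
The group $H$ is reductive and the center of $H^0$ consists of scalars. If $\mu$ is a root of unity, then $H^0=H'$ and Theorem \ref{main} applies. It also applies if $H'$ has no non-constant invariant. We may therefore assume that $H^0=\C^*H'$ and that the first condition holds.

A character $\chi$ of $H^0$ occurring in $V_m$ satisfies $\chi^n=\det^{1-m}$, since the two sides agree on $\C^*$ and on $H'$. Choose $\gamma\in\Gamma\cap H^0$ with $\det\gamma=\mu^e$, $e\neq0$. Then
$$
|\chi(\gamma)-1|\geq c\min\big(1,|\mu^{e(1-m)}-1|\big).
$$
Hence $\Gamma$ is centrally Brjuno unless the second condition holds.

Assume now that it holds. The group $H\cap SL_n(\C)$ contains $H'$ with finite index. So it has a non-constant homogeneous invariant $q$, whose degree $d$ may be taken to be a multiple of $n$. Since $H=\C^*(H\cap SL_n(\C))$, we have $q\circ\gamma=(\det\gamma)^{d/n}q$ for $\gamma\in H$.

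The multiplier $\nu=\mu^{d/n}$ does not satisfy the Brjuno condition. By the theorem of J.-C. Yoccoz \cite{Yo}, the formal linearization $\psi$ of $\varphi(x)=\nu x+x^2$ diverges. Put
$$
\Phi(z)=\Big(\frac{\psi(q(z))}{q(z)}\Big)^{1/d}z .
$$
Then $q\circ\Phi=\psi\circ q$, so $\Phi$ diverges. If $\gamma\in\Gamma$ and $\det\gamma=\mu^j$, then
$$
\Phi\circ\gamma\circ\Phi^{-1}(z)=\Big(\frac{\varphi^{\circ j}(q(z))}{\nu^jq(z)}\Big)^{1/d}\gamma z,
$$
which converges. So $G=\Phi\Gamma\Phi^{-1}$ is a formally linearizable group of holomorphic germs. Two formal linearizations of $G$ differ by a map which is tangent to the identity and commutes with $H\supset\C^*$, that is, by the identity. Hence $G$ is not holomorphically linearizable.
\end{proof}

\section{Non-commutative families of totally real $n$-manifolds}

Let $M=\{M_i\}_{i=1,\ldots,m}$ be a family of germs at the origin of real analytic totally real $n$-submanifolds of $\C^n$. Let $\rho_i(z)=B_i\bar z+O(2)$ be the anti-holomorphic involution whose fixed point set is $M_i$. We have $B_i\bar B_i=I$ and $T_0M_i=\{z=B_i\bar z\}$. As in \cite{Sto}, let $G_M$ be the group generated by the germs $\rho_i\circ\rho_j$. Its linear part $\Gamma_M$ is generated by the matrices $B_i\bar B_j$, and depends only on the tangent planes.

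\begin{defis}
The family $M$ is {\bf formally} (resp. {\bf holomorphically}) {\bf straightenable} if a formal (resp. holomorphic) diffeomorphism tangent to the identity maps each $T_0M_i$ onto $M_i$.
\end{defis}

\begin{theos}\label{straight}
Assume that $\Gamma_M$ is centrally Brjuno, for instance that its Zariski closure is semisimple or contains $SL_n(\C)$ with $n\geq2$. If $M$ is formally straightenable, then it is holomorphically straightenable.
\end{theos}

\begin{proof}
A formal anti-holomorphic map is determined by its restriction to a totally real $n$-plane. Hence a formal straightening conjugates each $\rho_i$ to its linear part, and it linearizes $G_M$. By Theorem \ref{main}, $G_M$ is holomorphically linearizable. It has index two in the group generated by the $\rho_i$. By Lemma \ref{average}, the $\rho_i$ are simultaneously and holomorphically linearizable, and their fixed point sets become the tangent planes.
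\end{proof}

\begin{coros}
Let $n\geq2$ and $m\geq3$. There is a proper real algebraic subset $Z$ of the space of $m$-tuples of totally real planes such that every formally straightenable family whose tuple of tangent planes is not in $Z$ is holomorphically straightenable. Moreover, $Z$ does not contain all tuples of Lagrangian planes.
\end{coros}

\begin{proof}
Let $x$ and $y$ be the images of $B_2\bar B_1$ and $B_3\bar B_1$ in the adjoint representation on $\mathfrak{sl}_n$. By Jordan's theorem, there is an integer $e\geq1$ such that the $e$-th powers commute in every finite subgroup of $GL(\mathfrak{sl}_n)$. We define the complement of $Z$ by two Zariski open conditions: $x$ and $y$ generate the algebra $\mathrm{End}(\mathfrak{sl}_n)$, and $x^e$ does not commute with $yx^ey^{-1}$.

Under these conditions, the adjoint image of $H$ is infinite. Its Lie algebra is a non-zero invariant subspace of $\mathfrak{sl}_n$, hence all of it. So $H$ contains $SL_n(\C)$ and Theorem \ref{straight} applies.

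It remains to give an example outside $Z$. Take $B_1=I$. Let $B_2$ be a diagonal unitary matrix whose powers are Zariski dense in the diagonal torus, and let $B_3$ be the matrix of the discrete Fourier transform. These matrices are unitary and symmetric, so the three planes are Lagrangian. The Lie algebra of $H$ contains the diagonal matrices and $B_3E_{11}B_3^{-1}$, which has no zero entry. It is therefore $\mathfrak{gl}_n$, and the first condition holds. The second one holds because the diagonal torus and its conjugate by $B_3$ do not commute, even modulo scalars.
\end{proof}

\begin{rems}
For Lagrangian tangent planes, $\Gamma_M$ lies in $U(n)$. All its elements then have their eigenvalues on the unit circle, and the corollary requires no arithmetical condition on them.
\end{rems}

\section{CR singularities of maximum complex tangent}

Let $C$ be a complex $p\times p$ matrix. In $\C^{2p}$, with coordinates $(z,\zeta)\in\C^p\times\C^p$, we consider the quadric
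$$
Q_C:\quad\zeta_j=\big(\bar z_j+(Cz)_j\big)^2,\qquad j=1,\ldots,p,
$$
and a real analytic perturbation of it,
$$
M:\quad\zeta_j=E_j(z,\bar z)=\big(\bar z_j+(Cz)_j\big)^2+O(3),\qquad j=1,\ldots,p.
$$
Quadrics of this kind and their deck transformations were introduced in \cite{GS}. For $p=1$, $Q_C$ is equivalent to the Bishop quadric with invariant $1/(2|C|)$.

\subsection{Complexification and linear reflections}

We replace $\bar z$ by an independent variable $w$, and we set
$$
\ell_j=w_j+(Cz)_j,\qquad\ell'_j=z_j+(\bar Cw)_j,\qquad\rho(z,w)=(\bar w,\bar z),
$$
$$
\pi_0(z,w)=(z,\ell_1^2,\ldots,\ell_p^2),\qquad\pi(z,w)=(z,E(z,w)).
$$
Then $Q_C=\pi_0(\mathrm{Fix}\,\rho)$ and $M=\pi(\mathrm{Fix}\,\rho)$. Since $E_j(0,w)=w_j^2+O(3)$, both $\pi_0$ and $\pi$ are finite germs of multiplicity $2^p$.

Let $(e_j)$ be the canonical basis of $\C^p$, and let $v_j=(0,e_j)$ and $v'_j=(e_j,0)$. The deck transformations of $\pi_0$ are generated by the reflections
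$$
\tau_j=\Id-2\ell_j(\cdot)\,v_j,\qquad\text{and we put}\qquad\tau'_j=\rho\tau_j\rho=\Id-2\ell'_j(\cdot)\,v'_j .
$$
Let $\Gamma_C$ be the group generated by these $2p$ reflections.

\begin{lemms}\label{reflections}
Assume that $p\geq2$, that no entry of $C$ vanishes, and that
$$
\det(I-C\bar C)\neq0,\qquad 4|C_{11}|^2\notin\{1,2\},\qquad4C_{21}\bar C_{12}\notin\{1,2\}.
$$
Then the identity component of the Zariski closure of $\Gamma_C$ is semisimple.
\end{lemms}

\begin{proof}
The forms $\ell_j,\ell'_j$ are independent, so a non-zero invariant subspace contains one of the vectors $v_j,v'_j$. Since $\ell_i(v'_j)=C_{ij}$ and $\ell'_j(v_i)=\bar C_{ji}$ do not vanish, it contains all of them. Thus $\Gamma_C$ is irreducible and $H$ is reductive.

The group $\Gamma_C$ permutes transitively the weight spaces of the connected center $Z$ of $H^0$. If there is only one weight space, then $Z$ consists of scalars of determinant one. It is then trivial, as required.

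Otherwise, one of the generators $\tau$ moves a weight space. The map $\tau-\Id$, which has rank one, is injective on that space. So all the weight spaces are lines. Each generator then either changes the sign of one line or exchanges two lines, and it fixes the other lines pointwise.

Consider two such reflections $\Id-2\ell(\cdot)v$ and $\Id-2\ell'(\cdot)v'$, with $v,v'$ independent. Unless they exchange the same two lines, a direct computation gives $4\ell(v')\ell'(v)\in\{0,1,2\}$. Our assumptions therefore force $\tau_1$, $\tau'_1$ and $\tau_2$ to exchange the same two lines. This is impossible, since $v_1$, $v'_1$ and $v_2$ are independent.
\end{proof}

\subsection{Equivalence with the quadric}

\begin{theos}
Assume that $\Gamma_C$ is centrally Brjuno, for instance that $C$ satisfies the algebraic conditions of Lemma \ref{reflections}. If $M$ is formally equivalent to $Q_C$, then it is holomorphically equivalent to $Q_C$.
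\end{theos}

\begin{proof}
The passage from manifolds to deck transformations follows \cite{MW,GS}. A formal equivalence $\hat\Psi$ from $Q_C$ to $M$ induces a formal diffeomorphism $\hat\Phi$ of the complexifications, such that
$$
\pi\circ\hat\Phi=\hat\Psi\circ\pi_0,\qquad\hat\Phi\circ\rho=\rho\circ\hat\Phi .
$$
The formal maps $f_j=\hat\Phi\circ\tau_j\circ\hat\Phi^{-1}$ satisfy $\pi\circ f_j=\pi$. Since $\pi$ is finite, each coordinate function $u$ is a root of a monic polynomial with coefficients in $\pi^*{\cal O}_{2p}$. The series $u\circ f_j$ is a root of the same polynomial. As ${\cal O}_{2p}$ is algebraically closed in its completion, $f_j$ converges.

The germs $f_j$ and $\rho f_j\rho$ generate the group $\hat\Phi\Gamma_C\hat\Phi^{-1}$. It is formally linearizable, and its linear part is conjugate to $\Gamma_C$. By Theorem \ref{main} and Lemma \ref{average}, a holomorphic germ linearizes $\rho$ and the $f_j$ simultaneously. Composing it with $D\hat\Phi(0)$, we get a holomorphic diffeomorphism $\Phi$ such that
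$$
f_j\circ\Phi=\Phi\circ\tau_j,\qquad\Phi\circ\rho=\rho\circ\Phi .
$$
In the coordinates $(z,\ell)$, the map $\pi\circ\Phi$ is even in each $\ell_j$. Hence $\pi\circ\Phi=\Psi\circ\pi_0$ for some holomorphic germ $\Psi$. Since $\pi$ and $\pi_0$ have the same multiplicity, $\Psi$ has multiplicity one, so it is a diffeomorphism. Finally, $\Phi$ preserves $\mathrm{Fix}\,\rho$, and therefore $\Psi(Q_C)=M$.
\end{proof}

\end{document}
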